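# Spectral gap for Ruelle resonances and semiclassical zeta functions in dimension 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the high-frequency zeros of dynamical zeta functions for contact hyperbolic flows in dimension 3. We define an explicit abscissa from entropy and Lyapunov exponents and show that, apart from one family of exceptions, the zeros stay strictly to its left. It follows that Tsujii's essential spectral gap for the geodesic flow of a closed negatively curved surface is optimal only in constant curvature. It also follows that the Gutzwiller–Voros zeta function of several convex obstacles in the plane has a zero-free strip beyond the imaginary axis, with no pressure condition. The proof carries the clouds and the fractal uncertainty principle of [Va] from open quantum maps over to transfer operators.

## 1. Introduction

**Ruelle resonances and spectral gap.** Let $\varphi_t=e^{tX}$ be the geodesic flow on the unit tangent bundle of a closed connected surface of negative curvature. For smooth $f,g$, the Laplace transform of
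$$C_{f,g}(t)=\int f\cdot(g\circ\varphi_t)\,d\mathrm{vol}$$
continues meromorphically to $\mathbb C$ [FS]. The poles that occur are the *Ruelle resonances*. For an invariant probability measure $\mu$, let $H(\mu)$ be its entropy and $\chi(\mu)$ its mean positive Lyapunov exponent. Put $\chi_{\min}=\min_\mu\chi(\mu)$.

Tsujii [Ts] proved that, for every $\varepsilon>0$, only finitely many resonances satisfy $\operatorname{Re}z>-\chi_{\min}/2+\varepsilon$. In constant curvature, infinitely many lie on the line $\operatorname{Re}z=-\chi_{\min}/2$. We show that this is the only case in which the bound is optimal. Set
$$\Gamma=\min_\mu\,\max\big(\tfrac12\chi(\mu),\ \chi(\mu)-H(\mu)\big)\ \ge\ \tfrac12\chi_{\min}.$$

**Theorem A.** *If the curvature is not constant, there is $\beta>0$ such that only finitely many resonances $z_1,\dots,z_N$ lie in $\{\operatorname{Re}z\ge-\Gamma-\beta\}$. For smooth $f,g$ there are polynomials $Q_j$ such that*
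$$C_{f,g}(t)=\sum_{j=1}^NQ_j(t)e^{z_jt}+O\big(e^{-(\Gamma+\beta)t}\big),\qquad t\to+\infty .$$

If $\chi_{\min}$ is attained only on a closed geodesic, then $\Gamma>\chi_{\min}/2$ and part of the improvement is explicit. If the curvature is at most $-1$ and equals $-1$ outside a small disc, then $\Gamma=\chi_{\min}/2$ and the whole gain comes from the fractal uncertainty principle.

**Semiclassical zeta functions.** Consider the billiard outside at least three smooth convex obstacles in $\mathbb R^2$ with positive curvature, none of which meets the convex hull of two others. A closed orbit $\gamma$, possibly repeated, has a period $T_\gamma$, a primitive period $T_\gamma^\#$, a linearized Poincaré map $P_\gamma$ and $m_\gamma$ reflections. Since [GR], resonances have been computed in physics from the zeros of
$$Z_{\rm sc}(z)=\exp\Big(-\sum_\gamma\frac{T^\#_\gamma}{T_\gamma}\,\frac{(-1)^{m_\gamma}e^{-zT_\gamma}}{|\det(I-P_\gamma)|^{1/2}}\Big).$$
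The series converges absolutely to the right of the pressure $\Pr=\max_\mu(H(\mu)-\frac12\chi(\mu))$. The spectral gap of [Va] concerns the Laplacian, whose resonances are not known to determine the zeros of $Z_{\rm sc}$.

**Theorem B.** *There are $\beta,\lambda_0>0$ such that $Z_{\rm sc}$ continues holomorphically, without zeros, to*
$$\{\operatorname{Re}z>\min(0,\Pr)-\beta,\ |\operatorname{Im}z|>\lambda_0\}.$$

The new case is $\Pr>0$. Both theorems follow from Theorem 2 below, which allows general potentials and flows.

**Earlier work.** Two kinds of bounds were known.

- Dolgopyat's method [Do] gives a strip of unspecified width beyond the pressure. See [St, Na, PS] for open systems.
- An $L^2$ argument gives the *unitarity bound*, which is $-\chi_{\min}/2$ in Theorem A and $0$ in Theorem B. See [Ts, NZ, FT1, FT2] for contact Anosov flows and [AFW] for open partially expanding maps. For the latter, Faure and Weich [FW] also obtained an intermediate bound.

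Bourgain and Dyatlov [BD] crossed the unitarity bound for convex cocompact surfaces of constant curvature. Dyatlov and Zworski [DZ] derived that gap from the fractal uncertainty principle using transfer operators, and theirs is the work closest to ours. Cohen and Dyatlov [CD] recently gave explicit gaps for these surfaces near dimension $1/2$. The variable curvature results [DJN, Va, Ta] concern quantum operators. To our knowledge, Theorem A and the case $\Pr>0$ of Theorem B were open.

**A model example.** For the baker's map $(u,s)\mapsto(Mu-j,(s+j)/M)$, the action of one step is $ju$. Along a word $a=a_0\dots a_{n-1}$ the action is affine in the final position, with slope $\eta_a=\sum_k a_kM^{k-n}$. Twist the transfer operator by the action at frequency $\lambda$ and give each branch the weight $M^{-1/2}$. On an interval of length $M^n/\lambda$, its $n$-th power is essentially a unitary Fourier transform of order $M^n$, applied to the values of $f$ on intervals of length $1/\lambda$. This is the unitarity bound. If one digit is forbidden, both rows and columns are restricted to Cantor sets, and the norm decays.

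**Sketch of proof.**

- We take the main idea from [Va], which builds on [DJN]. The invariant foliations are $C^{1+\alpha}$, so phases are linear on *clouds* of width $h^{1/(1+\alpha)}$, where $h=1/|\lambda|$. The fractal uncertainty principle then applies cloud by cloud.
- The same regularity gives the one-sided weights a Hölder exponent $r>1/2$. This makes their oscillation negligible at the unitarity bound.
- Our norm transfers half of the weight from the past to the future. The transfer operator is then controlled by a Fourier matrix weighted on both sides.
- We bound this matrix using [BD] and the counting argument of [DJ1], or by interpolating with the Dolgopyat-type argument of [DJ2].

**Restrictions.** We need a contact structure and one-dimensional unstable leaves. The number $\beta$ is not explicit, and we do not reach the abscissa conjectured in [FW].

**Plan of the paper.** Section 2 states the main theorem and its applications. Section 3 reduces flows to transfer operators. Section 4 introduces the partitions and the norm. Section 5 reduces the theorem to a matrix estimate, which Section 6 proves.

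## 2. Main theorem and applications

### 2.1. Twisted transfer operators

Let $\Sigma$ be an infinite irreducible subshift of finite type, with shift $\sigma$. We write its points $p=(y.x)$, with past $y=\dots p_{-2}p_{-1}$ and future $x=p_0p_1\dots$. Let $\Sigma^+$ be the set of futures and $\Sigma_i^-$ the set of pasts that may precede the letter $i$.

All words are admissible. A word $w$ has length $\ell(w)$, and $[w]$ is the set of futures beginning with $w$. For a function $\phi$ on $\Sigma^+$, $\phi_a(x)$ denotes its Birkhoff sum of length $\ell(a)$ at $ax$.

Fix a positive Hölder function $\psi$ on $\Sigma$. The *size* $|w|$ is the supremum of $\exp(-\sum_{k<\ell(w)}\psi(\sigma^kp))$ over those $p$ whose future lies in $[w]$. Thus $|\emptyset|=1$ and
$$|vw|\le|v||w|\le C|vw|,\qquad e^{-C\ell(w)}\le|w|\le e^{-\ell(w)/C}.\tag{2.1}$$
Let $d(x,x')$ be the size of the longest common prefix, and $d(y,y')$ that of the longest common suffix. These are ultrametrics. We write $C^r$ for the $r$-Hölder functions on $(\Sigma^+,d)$. We make two assumptions.

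**(Cyl)** There are bounded maps $u:\Sigma^+\to\mathbb R$ and $s_i:\Sigma_i^-\to\mathbb R$. For each nonempty word $w$, the set $u([w])$ has diameter at most $C|w|$ and contains a point $t_w$ such that
$$x_0=w_0,\quad|u(x)-t_w|\le|w|/C\quad\Longrightarrow\quad x\in[w].$$
The same holds for $s_i$ and the sets of pasts ending with a given word.

**(Twist)** We are given a real function $\tau$ on $\Sigma^+$, a number $\alpha\in(0,1)$, and $\alpha$-Hölder functions $\varrho_i$ on $\mathbb R^2$ with $C^{-1}\le\varrho_i\le C$. Each word $a$ is a suffix of a past $y_a$ such that, if $ai$ is admissible and $x,x'\in[i]$,
$$\tau_a(x)-\tau_a(x')=\int_{u(x')}^{u(x)}\Theta_i\big(t,s_i(y_a)\big)\,dt,\qquad\Theta_i(t,s)=\int_0^s\varrho_i(t,s')\,ds'.\tag{2.2}$$

In particular, the functions $\tau_a$ are uniformly Lipschitz on each $[i]$. We sometimes assume in addition:

**(Cantor)** The maps $u|_{[i]}$ and $s_i$ are bi-Lipschitz for $d$.

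We call a family $(B_a)$ indexed by words a *reference weight* if it has one of the following forms.

- **(W1)** $B_a=(\mu([a])\,|a|^{-1/2})^{1/q}$, where $1\le q<\infty$ and $\mu$ is the Gibbs measure of a Hölder potential.
- **(W2)** $B_a=e^{-c\,\mathbf n(a)}$, where $c>0$ and $\mathbf n(a)$ counts the occurrences in $a$ of a fixed word $\mathbf o$.
- **(W3)** $B_a=1$, and (Cantor) holds.

For a complex $\phi\in C^r$ and $\lambda\in\mathbb R$, put
$$\mathcal L_af(x)=e^{\phi_a(x)-i\lambda\tau_a(x)}f(ax),\qquad\mathcal L=\sum_{\ell(a)=1}\mathcal L_a,$$
with $\mathcal L_af(x)=0$ if $ax$ is not admissible.

**Theorem 1.** *Assume (Cyl) and (Twist). Let $r\in(\frac12,1]$ and let $B$ be a reference weight. There is $\beta>0$ such that, for every $C_0$, there are $C,A,\lambda_0$ with the following property. If $\|\phi\|_{C^r}\le C_0$ and*
$$\sup|e^{\phi_a}|\le C_0\,e^{\beta\ell(a)}|a|^{1/2}B_a\quad\text{for all words }a,\tag{2.3}$$
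*then $\|\mathcal L^n\|_{C^r\to C^r}\le C|\lambda|^Ae^{-\beta n}$ for all $n\ge0$ and $|\lambda|\ge\lambda_0$.*

### 2.2. Applications of the theorem

We consider a hyperbolic invariant set $\mathcal T$ in one of three situations.

- **(I)** $\mathcal T$ is a closed connected 3-manifold with a smooth contact Anosov flow.
- **(II)** $\mathcal T$ is a basic set of topological dimension one for a smooth Reeb flow on a 3-manifold, and is not a single closed orbit.
- **(III)** $\mathcal T$ is the trapped set of a billiard as in Theorem B.

Let $V$ be a smooth complex function, let $\kappa\in\mathbb R$, and set $c_\gamma=\exp\int_\gamma V$. In case (III) we take $V=0$ and also allow $c_\gamma=(-1)^{m_\gamma}$. Define
$$Z(z)=\exp\Big(-\sum_{\gamma\subset\mathcal T}\frac{T^\#_\gamma}{T_\gamma}\,\frac{c_\gamma e^{-zT_\gamma}}{|\det(I-P_\gamma)|^{\kappa}}\Big).$$
For $\kappa=0$ this is Ruelle's zeta function. For $\kappa=1$ its zeros are the Ruelle resonances of $-X+V$ [DG]. With $\mu$ ranging over the invariant probability measures on $\mathcal T$, put
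$$\mathcal D(\mu)=\int\operatorname{Re}V\,d\mu+(\tfrac12-\kappa)\chi(\mu),\qquad\omega_*=\max_\mu\Big(\mathcal D(\mu)-\big(\tfrac12\chi(\mu)-H(\mu)\big)_+\Big).$$
The number $\omega_*$ is at most the unitarity bound $\max\mathcal D$, and at most the pressure bound $\max(\mathcal D+H-\chi/2)$.

**Theorem 2.** *In case (I), assume that $\mathcal D$ does not take the same value on all closed orbits. Then, in all three cases, there are $\beta,\lambda_0,A,C>0$ such that $\log Z$ continues holomorphically to*
$$\Omega=\{\operatorname{Re}z>\omega_*-\beta,\ |\operatorname{Im}z|>\lambda_0\},$$
*where $|\log Z(z)|\le C|z|^A$. In case (I) with $\kappa=1$, the Laplace transform of*
$$t\mapsto\int f\cdot e^{\int_0^tV\circ\varphi_s\,ds}\,(g\circ\varphi_t)\,d\mathrm{vol}$$
*is also holomorphic in $\Omega$, and is bounded there by $C|z|^A\|f\|_{C^1}\|g\|_{C^1}$.*

*Remark.* The assumption in case (I) cannot be dropped. If $\kappa=1$, $V$ is real and $\mathcal D$ is constant, the first band of resonances accumulates on $\operatorname{Re}z=\omega_*$ [FT2].

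*Proof of Theorems A and B.* For Theorem B, take $\kappa=1/2$. Then $\mathcal D=0$ and $\omega_*=\min(0,\Pr)$.

For Theorem A, take $V=0$ and $\kappa=1$, so that $\omega_*=-\Gamma$. If all closed geodesics had the same Lyapunov exponent, Livšic's theorem would make the Liouville measure the measure of maximal entropy. The curvature would then be constant, by Katok's theorem [Ka]. So Theorem 2 applies, and only finitely many resonances lie in $\operatorname{Re}z\ge-\Gamma-\beta$ once $\beta$ is decreased. We may assume none lies on the boundary line.

Let $R(z)=(z+X)^{-1}$, $z_0=-\Gamma-\beta-1$ and $k>A+1$. We have
$$R(z)f=\sum_{j<k}\frac{(-X-z_0)^jf}{(z-z_0)^{j+1}}+\frac{R(z)(-X-z_0)^kf}{(z-z_0)^k}.$$
The sum contributes $O(t^ke^{z_0t})$ to the correlation. The last term, paired with $g$, is integrable on vertical lines. Invert its Laplace transform and move the contour to $\operatorname{Re}z=-\Gamma-\beta$. ∎

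## 3. Preliminaries

We write $a\asymp b$ when $a/b$ lies between two positive constants.

### 3.1. Geometry of cylinders

**Lemma 3.1.** *The following statements hold, and (i) and (ii) also hold for pasts.*

1. *We have $\sum_{\ell(w)=n}|w|\le C$. In a family of disjoint cylinders of size $\asymp t$, at most $C(1+t'/t)$ have an image under $u$ meeting a given interval of length $t'$.*
2. *If $0<t\le|w|$, there are $x,x'\in[w]$ with $t/C\le|u(x)-u(x')|\le t$.*
3. *A reference weight satisfies $B_{vw}\asymp B_vB_w$ and $|\log B_w|\le C\ell(w)$. For some $\varepsilon>0$,*
$$|a|^{1/2}B_a\le Ce^{-\varepsilon\ell(a)},\qquad\sum_{\ell(a)=n}|a|^{1/2+r}B_a\le Ce^{-\varepsilon n}.\tag{3.1}$$

*Proof.* For disjoint cylinders with the same first letter, the intervals of centre $t_w$ and radius $|w|/2C$ are disjoint. Otherwise (Cyl) would put a point of the smaller cylinder in the larger one. This gives (i).

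For (ii), choose an extension of $w$ of size $\asymp t$ whose image has diameter at most $t$. It has two disjoint extensions by boundedly many letters, and we take their central points.

In (iii), only (3.1) needs comment. For (W2) and (W3), use $B_a\le1$, (i) and $r>1/2$. For (W1), use $\mu([a])\le Ce^{-\varepsilon\ell(a)}$, Hölder's inequality, and
$$|a|^{1/2+r}B_a\le\mu([a])^{1/q}\,|a|^{1-1/q}\,|a|^{r-1/2}.\qquad∎$$

### 3.2. Markov coding and adapted charts

We recall three standard facts about situations (I)–(III).

**Coding** ([Ra] for (I), [Bo] for (II), [Mo] for (III)). There are small transversal discs, a subshift $\Sigma$, and a continuous map $\pi$ from $\Sigma$ to the discs. Each transition has a smooth map $F$ and a smooth time function $\tilde\tau$, with $\pi\circ\sigma=F\circ\pi$. The suspension of $\Sigma$ under $\tilde\tau\circ\pi>0$ is a finite-to-one extension of the flow on $\mathcal T$.

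In (II) and (III) this extension is a conjugacy. In (I) the sets $R_i=\pi\{p_0=i\}$ are rectangles bounded by stable and unstable arcs, and the coding is one-to-one over the orbits that avoid these arcs. A weak stable or unstable leaf contains at most one closed orbit, so only finitely many primitive closed orbits are miscounted.

The discs carry a one-form $\vartheta$ with $d\vartheta\ne0$, namely the contact form or the Liouville form on the boundary. It satisfies
$$F^*\vartheta-\vartheta=d\tilde\tau.\tag{3.2}$$

**Regularity** ([HK] for (I), [Va, Theorem 5 and §3.4.2] for (II) and (III)). For some $\alpha\in(0,1)$, the stable and unstable directions extend to $C^{1+\alpha}$ line fields tangent to the local invariant manifolds. Their first integrals give a $C^{1+\alpha}$ chart $(u,s)$ from a neighbourhood of $R_i$ onto a box. In this chart, stable leaves are vertical and unstable leaves are horizontal.

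Thus $u(\pi p)$ depends only on the future, and $s(\pi p)=s_i(y)$ only on the past and on $p_0=i$. The function $\tilde\psi=\log\|dF|_{E^u}\|$ is $C^{1+\alpha}$. We let $\psi$ be a positive Birkhoff average of $\tilde\psi\circ\pi$.

**Bounded distortion.** Along a word $w$, unstable lengths are multiplied by $\asymp|w|^{-1}$. Since $F$ preserves area, stable lengths are multiplied by $\asymp|w|$.

In (II) and (III), injectivity of $\pi$ and bounded distortion give (Cantor), which implies (Cyl). In (I), the sets $u([w])$ are intervals of length $\asymp|w|$. Their interiors are disjoint for disjoint cylinders with the same first letter, so (Cyl) holds with $t_w$ the midpoint. The same applies to pasts.

From now on we regard $\tilde\tau$ and $\tilde\psi$ as functions on $\Sigma$, with the distance $\max(d(x,x'),d(y,y'))$. Fix a past $y^i\in\Sigma_i^-$ for each letter, normalize $s_i(y^i)=0$, and put $y_a=y^{a_0}a$.

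**Lemma 3.2.** *There is a Lipschitz function $\varkappa$ on $\Sigma$ such that $\tau=\tilde\tau+\varkappa-\varkappa\circ\sigma$ depends only on the future and satisfies (Twist).*

*Proof.* In the chart of $R_i$, write $d\vartheta=\varrho_i\,ds\wedge du$. After possibly changing the sign of $s$, the function $\varrho_i$ is positive and $\alpha$-Hölder. Extend it to $\mathbb R^2$ with the same bounds.

Let $\varkappa(u,s)$ be the integral of $\vartheta$ along the path that runs from a fixed point of $\{s=0\}$ horizontally to $(u,0)$, then vertically to $(u,s)$. For an arc $c$, let $\mathcal I(c)$ be $\int_c\vartheta$ minus the increment of $\varkappa$ along $c$.

On vertical arcs, $\mathcal I=0$. On the horizontal arc from $(u',s)$ to $(u,s)$, Stokes' formula gives $\mathcal I=\int_{u'}^u\Theta_i(t,s)\,dt$. In particular $\varkappa$ is Lipschitz.

By (3.2), the increment along $c$ of the $n$-th Birkhoff sum of $\tau$ equals $\mathcal I(F^nc)-\mathcal I(c)$. Taking $c$ vertical and $n=1$ shows that $\tau$ depends only on the future. Taking $n=\ell(a)$ and the arc of $\{s=0\}$ from $\pi(y^{a_0}.ax')$ to $\pi(y^{a_0}.ax)$ gives (2.2). ∎

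The next statement is Sinai's lemma. It is here that $C^{1+\alpha}$ regularity pushes the exponent above $1/2$.

**Lemma 3.3.** *Let $r=(1+\alpha)/2$, and let $\Phi(p)=\Phi_{p_0p_1}(\pi p)$ with each $\Phi_{ij}$ of class $C^{1+\alpha}$. There is an $r$-Hölder function $\Xi$ on $\Sigma$ such that $\Phi^+=\Phi+\Xi\circ\sigma-\Xi$ depends only on the future and belongs to $C^r$.*

*Proof.* Let $p^\flat=(y^{p_0}.x)$ and set
$$\Xi(p)=\sum_{k\ge0}\big(\Phi(\sigma^kp)-\Phi(\sigma^kp^\flat)\big).$$
The $k$-th term is $O(t_k)$, where $t_k=|p_0\dots p_{k-1}|$. The function $\Xi$ is Lipschitz in the past, and $\Phi^+(p)=\Phi(p^\flat)+\Xi(\sigma p^\flat)$.

Now let $p,p'$ have the same past, and futures with a longest common prefix of length $n\ge2$ and size $t$. For $k\le n-2$, the $k$-th term of $\Xi(p)-\Xi(p')$ is a second difference of a $C^{1+\alpha}$ function over a coordinate rectangle with sides $O(t_k)$ and $O(t/t_k)$. It is therefore bounded by
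$$C\min\big(t_k(t/t_k)^\alpha,\ (t/t_k)\,t_k^\alpha\big).$$
Use the first bound when $t_k\le\sqrt t$ and the second otherwise. The two geometric sums are $O(t^r)$. The terms with $k\ge n-1$ add up to $O(t)$. ∎

### 3.3. Proof of Theorem 2 from Theorem 1

**Choice of the reference weight.** For $1\le q\le\infty$, put
$$\omega_q=\max_\mu\Big(\mathcal D(\mu)+\tfrac1q\big(H(\mu)-\tfrac12\chi(\mu)\big)\Big).$$
The expression in brackets is affine and upper semicontinuous in $\mu$, and affine in $1/q$. By the minimax theorem, $\omega_*=\min_q\omega_q$. Fix a minimizing $q$.

Let $\tilde V$ be the integral of $V$ over one return, or $i\pi$ if $c_\gamma=(-1)^{m_\gamma}$. Put
$$D=\big(\operatorname{Re}\tilde V+(\tfrac12-\kappa)\tilde\psi\big)^+-\omega_*\tau.$$
We claim that $e^{D_a}\le CB_a$ for some reference weight $B$.

If $q<\infty$, the potential $qD-\psi/2$ has zero pressure. Its Gibbs measure satisfies $\mu([a])\asymp e^{qD_a}|a|^{1/2}$, which gives (W1).

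If $q=\infty$, all periodic sums of $D$ are nonpositive. By Mañé's lemma [Bou], $D$ is cohomologous, through a continuous function, to some $D'\le0$. In (II) and (III) this gives (W3). In (I) some periodic sum is negative, so $D'\le-c$ on a cylinder $[\mathbf o]$. This gives (W2).

Now take $\lambda=\operatorname{Im}z$ and $\phi=(\tilde V-\kappa\tilde\psi)^+-(\operatorname{Re}z)\tau$. For $\omega_*-\beta'\le\operatorname{Re}z\le R$, estimate (2.3) holds with $C\beta'$ in place of $\beta$. If $\beta'$ is small and $|\lambda|$ is large, Theorem 1 and (3.1) give $\varepsilon>0$ such that
$$\|\mathcal L^n\|\le C|z|^Ae^{-\varepsilon n},\qquad\sum_{\ell(a)=n}|a|^r\sup|e^{\phi_a}|\le Ce^{-\varepsilon n},\qquad\sup|e^{\phi_a}|\le Ce^{-\varepsilon\ell(a)}.\tag{3.3}$$
We fix $R$ so large that the conclusions of Theorem 2 are trivial for $\operatorname{Re}z\ge R-1$.

**Closed orbits.** We use Ruelle's telescoping argument, as in [PoS]. Choose $x_w\in[w]$ for each nonempty word, with $x_w=www\dots$ whenever this is admissible. Put
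$$Z_n^{(m)}=\sum_{\ell(w)=m}(\mathcal L^n1_{[w]})(x_w),\qquad1\le m\le n.$$
Then $Z_n=Z_n^{(n)}$ is the sum, over the fixed points of $\sigma^n$, of the exponential of the $n$-th Birkhoff sum of $\phi-i\lambda\tau$.

For $\ell(w)=m$ we have $\mathcal L^n1_{[w]}=\mathcal L^{n-m}\mathcal L_w1$, and $\|\mathcal L_w1\|_{C^r}\le C|z|\sup|e^{\phi_w}|$. If $w^-$ is $w$ without its last letter, then $d(x_w,x_{w^-})\le C|w|$. Hence
$$|Z_n^{(m)}-Z_n^{(m-1)}|\le C|z|\,\|\mathcal L^{n-m}\|\sum_{\ell(w)=m}|w|^r\sup|e^{\phi_w}|\le C|z|^{A+1}e^{-\varepsilon n}.$$
Also $|Z_n^{(1)}|\le C\|\mathcal L^n\|$. So $\sum_nZ_n/n$ converges locally uniformly and is $O(|z|^{A+1})$.

This series differs from $-\log Z$ in two ways. First, if $\Lambda$ is the unstable multiplier, then $|\det(I-P_\gamma)|^{-\kappa}=|\Lambda|^{-\kappa}(1+O(|\Lambda|^{-1}))$. The resulting error series converges by the second bound in (3.3). Second, in case (I), finitely many primitive orbits are miscounted. Their repetitions give convergent series by the third bound. This proves the statement on $Z$.

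**Correlations.** Assume (I) and $\kappa=1$. The area form lifts to an invariant measure $\mu_L$ on $\Sigma$ with $\mu_L([w])\asymp|w|$. Up to normalization, it is the Gibbs measure of $-\tilde\psi$. We adjust $\psi^+=\tilde\psi^+$ by a $C^r$ coboundary so that its transfer operator fixes the constants and preserves $\mu_L$ [PP]. The bounds (3.3) still hold.

Cut the manifold into flow boxes over the rectangles. Orbit segments contained in one box contribute an entire function, bounded in vertical strips. By Lemmas 3.2 and 3.3, the rest of the Laplace transform is
$$\sum_{n\ge1}\int\tilde f\cdot\exp\Big(\sum_{k<n}(\tilde V^+-z\tau)\circ\sigma^k\Big)\cdot\tilde g\circ\sigma^n\,d\mu_L.\tag{3.4}$$
Here $\tilde f$ and $\tilde g$ are the weighted integrals of $f$ and $g$ over one return, multiplied by the exponentials of the coboundary terms. Their $r$-Hölder norms on $\Sigma$ are $O(|z|\,\|f\|_{C^1})$ and $O(|z|\,\|g\|_{C^1})$.

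The conditional expectation of $\tilde f$ given the future is
$$f^+(x)=\lim_{l\to\infty}\sum_{\ell(a)=l}e^{-\psi^+_a(x)}\tilde f(y_a.x).$$
These sums are bounded in $C^r$ by $C\|\tilde f\|$, and hence so is $f^+$.

Let $g^{(m)}(p)$ be the value of $\tilde g$ when the past before time $-m$ is replaced by $y^{p_{-m}}$, and put $g^{(-1)}=0$. Both $g^{(m)}-g^{(m-1)}$ and $\tilde g-g^{(m)}$ are $O(\|\tilde g\|\,|p_{-m}\dots p_{-1}|^r)$. The function $G_m=(g^{(m)}-g^{(m-1)})\circ\sigma^m$ depends only on the future. The $n$-th term of (3.4) therefore equals
$$\sum_{m=0}^n\int\mathcal L^m\big(G_m\,\mathcal L^{n-m}f^+\big)\,d\mu_L+O\Big(\|\tilde f\|\,\|\tilde g\|\sum_{\ell(a)=n}|a|^r\sup|e^{\phi_a}|\Big).$$
By (3.3), this is $O(n|z|^Ae^{-\varepsilon n}\|\tilde f\|\,\|\tilde g\|)$. Summing over $n$ finishes the proof. ∎

## 4. Construction of a refined partition

We now prove Theorem 1. By complex conjugation we may assume $\lambda>0$. Constants may depend on $C_0$, but the exponents $\varepsilon_j$ and the constant $C_1$ do not.

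### 4.1. Numerology

Put
$$h=1/\lambda,\qquad\delta=h^{\alpha/(1+\alpha)},\qquad\text{so that}\quad h/\delta=h^{1/(1+\alpha)}.$$
For $0<t<1$, let $\mathcal W(t)$ be the set of words of size at most $t$ whose proper prefixes all have size greater than $t$. Define $\mathcal W^*(t)$ in the same way with suffixes. These words have size $\asymp t$. The first family partitions the futures, and the second partitions the pasts.

We call the elements of $\mathcal W(h)$ *windows*, and those of $\mathcal W(h/\delta)$ *clouds*.

### 4.2. A weighted norm

For a word $v$, let
$$N_v(f)=\sup_{[v]}|f|+|v|^r\sup_{x\ne x'\in[v]}\frac{|f(x)-f(x')|}{d(x,x')^r}.$$
This norm is submultiplicative. Define
$$\|f\|_h^2=\sum_{v\in\mathcal W(h)}B_v\,N_v(f)^2.$$
Points in different windows are at distance greater than $h$. So, by Lemma 3.1, $\|\cdot\|_h$ is equivalent to the $C^r$ norm up to factors that are powers of $h$.

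### 4.3. Reduction to words of a given size

For $|\zeta|\le e^\beta$, put
$$\mathcal M_\zeta=\sum_{a\in\mathcal W^*(\delta)}\zeta^{\ell(a)}\mathcal L_a,\qquad\mathcal R_\zeta=\sum_{|a|>\delta}\zeta^{\ell(a)}\mathcal L_a,$$
where the empty word contributes the identity. The operator $\mathcal R_\zeta$ has polynomially many terms, each of norm at most a power of $1/h$.

Reading from the right, every word splits uniquely into blocks in $\mathcal W^*(\delta)$ and an initial word of size greater than $\delta$. Hence, as power series in $\zeta$,
$$\sum_n\zeta^n\mathcal L^n=\sum_k\mathcal M_\zeta^k\,\mathcal R_\zeta.$$
By Cauchy's inequality on $|\zeta|=e^\beta$, Theorem 1 follows from the next statement.

**Proposition 4.1.** *If $\beta$ is small, then $\|\mathcal M_\zeta f\|_h\le\frac12\|f\|_h$ for all $|\zeta|\le e^\beta$ and all small $h$.*

## 5. Reduction to a fractal uncertainty principle

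### 5.1. Straightening the phase on a cloud

Fix a cloud $w$ with first letter $i$, and a point $x_w\in[w]$. From now on, $a$ ranges over the words of $\mathcal W^*(\delta)$ that may precede $i$, and $b$ over the words such that $wb$ is a window. Choose $x_b\in[wb]$ and set
$$\xi(x)=\frac\delta h\big(u(x)-u(x_w)\big),\qquad\eta(y)=\Theta_i\big(u(x_w),s_i(y)\big),$$
$$\xi_b=\xi(x_b),\qquad\eta_a=\eta(y_a).$$
The map $s\mapsto\Theta_i(t,s)$ is a bi-Lipschitz homeomorphism of $\mathbb R$. By Lemma 3.1, both families $(\xi_b)$ and $(\eta_a)$ are bounded and have $O(1)$ points in each interval of length $\delta$. Define the matrix
$$K_w=(K_{ba}),\qquad K_{ba}=\delta^{1/2}B_b^{1/2}\,e^{-i\xi_b\eta_a/\delta}\,B_a^{1/2}.$$

**Proposition 5.1.** *There is $\varepsilon_1>0$ such that $\|K_w\|_{\ell^2\to\ell^2}\le C\delta^{\varepsilon_1}$ for every cloud $w$.*

We prove this in Section 6. In the rest of this section we deduce Proposition 4.1 from it.

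By (2.2), for $x\in[w]$,
$$\lambda\tau_a(x)=\lambda\tau_a(x_w)+\xi(x)\eta_a/\delta+E_a(x),\qquad|E_a(x)-E_a(x')|\le C\lambda|w|^\alpha d(x,x').$$
Since $\lambda|w|^{1+\alpha}\le1$, we have $N_w(e^{-iE_a})\le C$. This is the reason for the width of the clouds.

We also have $N_w(e^{\phi_a})\le C\sup|e^{\phi_a}|$, $N_w(f(a\,\cdot))\le CN_{aw}(f)$ and $\ell(a)\le C\log(1/\delta)$. Using (2.3), we can thus write on $[w]$
$$\mathcal M_\zeta f(x)=\delta^{1/2}\sum_aB_a^{1/2}e^{-i\xi(x)\eta_a/\delta}f_a(x),\tag{5.1}$$
where
$$N_w(f_a)\le C\delta^{-C_1\beta}B_a^{1/2}N_{aw}(f).\tag{5.2}$$

### 5.2. Freezing the amplitudes

**Lemma 5.2.** *For any functions $f_a$ on $[w]$, the right-hand side $S$ of (5.1) satisfies*
$$\sum_bB_b\,N_{wb}(S)^2\le C\|K_w\|^2\mathcal N^2,\qquad\mathcal N^2=\sum_aN_w(f_a)^2.$$

*Proof.* On $[wb]$, the function $p_b=(\xi-\xi_b)/\delta$ satisfies $N_{wb}(p_b)\le C$. Expanding $e^{-ip_b\eta_a}$ in a power series gives
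$$B_b^{1/2}N_{wb}(S)\le\sum_k\frac{C^k}{k!}\,N_{wb}\Big(\sum_aK_{ba}\eta_a^kf_a\Big).$$
The $\eta_a$ are bounded, so it suffices to prove
$$\sum_bN_{wb}(K_b\cdot\mathbf f)^2\le C\|K_w\|^2\mathcal N^2,$$
where $K_b$ is the row of index $b$ and $\mathbf f=(f_a)_a$. As an $\ell^2$-valued function, $\mathbf f$ satisfies
$$\|\mathbf f(x)\|\le\mathcal N,\qquad\|\mathbf f(x)-\mathbf f(x')\|\le\big(d(x,x')/|w|\big)^r\mathcal N.$$

Each row has norm at most $\|K_w\|$, and there are $O(1/\delta)$ rows. So $\mathbf f-\mathbf f(x_b)$ contributes at most $C\delta^{2r-1}\|K_w\|^2\mathcal N^2$.

It remains to treat the constants $\mathbf f(x_b)$. Choose $1=t_0>t_1>\dots>t_J=\delta$ with consecutive ratios between $2$ and $4$. The partition $\mathcal W(t_jh/\delta)$ has $O(1/t_j)$ cells in $[w]$. Choose a point in each cell, taking $x_b$ at the last level, and telescope:
$$\mathbf f(x_b)=\sum_{j=0}^J\mathbf g_j(b),\qquad\|\mathbf g_j(b)\|\le Ct_j^r\mathcal N.$$
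Here $\mathbf g_j(b)$ depends only on the cell of level $j$ containing $[wb]$. Applying the bound for $K_w$ once for each cell gives
$$\sum_b|K_b\cdot\mathbf g_j(b)|^2\le Ct_j^{2r-1}\|K_w\|^2\mathcal N^2.$$
Since $r>1/2$, the square roots of these bounds are summable in $j$. ∎

### 5.3. Summing over clouds

Multiply the estimate of Lemma 5.2 by $B_w$ and sum over $w$. By (5.2), Proposition 5.1 and $B_{vw}\asymp B_vB_w$,
$$\|\mathcal M_\zeta f\|_h^2\le C\delta^{2\varepsilon_1-2C_1\beta}\sum_{w,a}B_{aw}N_{aw}(f)^2.$$

We have $|aw|\asymp h$. If a window $v$ meets $[aw]$, one of the words $v$ and $aw$ extends the other by boundedly many letters. Hence $B_v\asymp B_{aw}$, and $N_{aw}(f)\le C\sum_vN_v(f)$, where the sum has boundedly many terms.

Each window arises from boundedly many pairs $(a,w)$, because $|a|\asymp\delta$ fixes the cutting point up to $O(1)$ letters. The sum over $w,a$ is therefore at most $C\|f\|_h^2$. Taking $\beta=\varepsilon_1/(2C_1)$ proves Proposition 4.1. ∎

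## 6. Application of the fractal uncertainty principle

### 6.1. Porous sets

A set is *$\nu$-porous on scales $\delta$ to $1$* if every interval $I$ with $\delta\le|I|\le1$ contains an interval of length $\nu|I|$ disjoint from the set. Let $\mathcal F_\delta$ be the unitary operator with kernel $(2\pi\delta)^{-1/2}e^{-i\xi\eta/\delta}$.

**Proposition 6.1** (Bourgain–Dyatlov [BD], in the form recalled in [Va, Proposition 6.1]). *For each $\nu>0$ there are $\varepsilon_0,C>0$ such that $\|1_X\mathcal F_\delta1_Y\|\le C\delta^{\varepsilon_0}$ whenever $X,Y\subset\mathbb R$ are $\nu$-porous on scales $\delta$ to $1$.*

**Lemma 6.2.** *The matrix $U=(\delta^{1/2}e^{-i\xi_b\eta_a/\delta})$ has norm $O(1)$. A submatrix whose points $\xi_b$ and $\eta_a$ form $\nu$-porous sets on scales $\delta$ to $1$ has norm $O(\delta^{\varepsilon_2})$, with $\varepsilon_2=\varepsilon_2(\nu)>0$.*

*Proof.* Put $\xi=\xi_b+\delta t$ and $\eta=\eta_a+\delta t'$, with $|t|,|t'|\le\nu/4$. Then
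$$e^{-i\xi_b\eta_a/\delta}=e^{-i\xi\eta/\delta}\sum_{k,l}\frac{(it\eta)^k(i\xi_bt')^l}{k!\,l!}.$$
Averaging over $t$ and $t'$ gives $U=\sum_{k,l}(k!\,l!)^{-1}P_{kl}^*\mathcal F_\delta Q_{kl}$. The operators $P_{kl}$ and $Q_{kl}$ send each basis vector to a function bounded by $C^{k+l+1}\delta^{-1/2}$ and supported within $\nu\delta/4$ of the corresponding point.

These supports have bounded overlap, so $\|P_{kl}\|,\|Q_{kl}\|\le C^{k+l+1}$. This proves the first claim. In the porous case the unions of the supports are $\nu/4$-porous, and Proposition 6.1 applies. ∎

### 6.2. Weights with holes

We prove Proposition 5.1 for (W2) and (W3).

**Lemma 6.3.** *There is $\nu_0>0$ such that every interval $I$ with $|I|\le1$ contains an interval $I'$ of length $\nu_0|I|$ with the following property.*

- *For (W3), $I'$ does not meet $u([i])$.*
- *For (W2), every $x\in[i]$ with $u(x)\in I'$ has a prefix $w'\mathbf o$ with $|w'|\asymp|I|$.*

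*The same holds for $s_i$, with suffixes $\mathbf oa'$.*

*Proof.* For (W3), suppose there is no such $I'$. Then two points of $u([i])$ at distance at least $|I|/2$ are joined by a chain in $u([i])$ with steps at most $3\nu_0|I|$. As $d$ is an ultrametric, (Cantor) gives $|I|\le C\nu_0|I|$. This is false for small $\nu_0$.

For (W2), we are done if the middle third of $I$ misses $u([i])$. Otherwise some cylinder in $[i]$ of size $\asymp|I|$ has its image in the middle half of $I$. By irreducibility, its word extends by boundedly many letters to a word $w'\mathbf o$. Take $I'$ centred at $t_{w'\mathbf o}$ and use (Cyl). ∎

For (W3), both families of points are uniformly porous on scales $\delta$ to $1$, and Lemma 6.2 gives the proposition.

For (W2), we use the counting argument of [DJ1]. Fix a large integer $M$, and let $m$ be the least integer with $M^{-m}\le\delta/2$. In each $M$-adic interval of the $\xi$-axis of length $M^{-k}$, $0\le k\le m$, mark one child lying in the subinterval supplied by Lemma 6.3. Let $S(b)$ be the set of levels $k$ at which $\xi_b$ lies in the marked child.

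If $k\in S(b)$, then $x_b$ has a prefix $w'\mathbf o$ with $|w'|\asymp M^{-k}h/\delta$. Except for boundedly many $k$, this occurrence of $\mathbf o$ lies inside $b$. Each occurrence accounts for boundedly many $k$. Hence, for some $c'>0$,
$$B_b^{1/2}\le Ce^{-c'\#S(b)}.$$

For a fixed set $S$, the points $\{\xi_b:S(b)=S\}$ form a $(4M^2)^{-1}$-porous set on scales $\delta$ to $1$. Indeed, at a level $k\notin S$ the marked children contain none of these points, and at a level $k\in S$ the unmarked children contain none. The same construction applies to the $\eta_a$.

Let $0<\theta<1/2$. The rows and columns with $\#S>\theta m$ contribute $O(e^{-c'\theta m})$ to $\|K_w\|$, because $U$ is bounded. The rest of the matrix splits into at most $Ce^{\theta'm}$ blocks, where $\theta'\to0$ as $\theta\to0$. Each block has norm $O(\delta^{\varepsilon_2})$. Since $m\asymp\log(1/\delta)$, a small fixed $\theta$ gives Proposition 5.1.

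### 6.3. Gibbs weights

Assume (W1). Define probability vectors on the rows and the columns by
$$\mu_b=\frac{\mu([wb])}{\mu([w])}\asymp\delta^{1/2}B_b^q,\qquad\mu_a=\frac{\mu([ai])}{\mu([i])}\asymp\delta^{1/2}B_a^q.$$
We prove the next lemma by the method of [DJ2].

**Lemma 6.4.** *There is $\varepsilon_3>0$ such that, for all $(g_a)$,*
$$\sum_b\mu_b\Big|\sum_a\mu_ag_ae^{-i\xi_b\eta_a/\delta}\Big|^2\le C\delta^{2\varepsilon_3}\sum_a\mu_a|g_a|^2.$$

*Proof.* Let $M$ be large, and let $m$ be the largest integer with $M^{-m}>\delta$. The constants below are independent of $M$ unless stated otherwise.

For $0\le k\le m$, let $\mathcal I_k$ be the words of $\mathcal W(M^{-k}h/\delta)$ that extend $w$. Let $\mathcal J_k$ be the words of $\mathcal W^*(M^k\delta)$ that may precede $i$. View these as groups of rows and of columns, with masses $\mu_I$ and $\mu_J$. For $I\in\mathcal I_k$, let $\hat I$ be the convex hull of $\xi([I])$. For $J\in\mathcal J_k$, put $\eta_J=\eta(y_J)$. For some $C_2$, we have $|\hat I|\le C_2M^{-k}$, and $\eta$ oscillates by at most $C_2M^k\delta$ on $J$. Define
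$$F_J(t)=\sum_{a\subset J}\frac{\mu_a}{\mu_J}g_ae^{-it(\eta_a-\eta_J)/\delta},$$
$$n(I,J)=\max\Big(\sup_{\hat I}|F_J|,\ \frac{\sup_{\hat I}|F_J'|}{4C_2M^k}\Big),\qquad\mathcal E_k=\sum_{I\in\mathcal I_k,\,J\in\mathcal J_k}\mu_I\mu_J\,n(I,J)^2.$$
Then $\mathcal E_0=\sum\mu_a|g_a|^2$. By Jensen's inequality, the left-hand side of the lemma is at most $\mathcal E_m$. It suffices to show that $\mathcal E_k\le(1-c(M))\mathcal E_{k-1}$ with $c(M)>0$.

Fix $I\in\mathcal I_{k-1}$ and $J\in\mathcal J_k$. Let $J'\in\mathcal J_{k-1}$ range over the parts of $J$, and put $p_{J'}=\mu_{J'}/\mu_J$. Then
$$F_J(t)=\sum_{J'}p_{J'}e^{-it(\eta_{J'}-\eta_J)/\delta}F_{J'}(t).\tag{6.1}$$
Let $\bar n=\sum p_{J'}n(I,J')$. On $\hat I$ we have $|F_J|\le\bar n$ and, for $M\ge4$, $|F_J'|/(4C_2M^k)\le\bar n/2$. Thus $n(I',J)\le\bar n$ for every child $I'$ of $I$.

We improve this for one child. By Lemma 3.1(ii), choose parts $J_1,J_2$ of $J$ with
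$$\Delta:=|\eta_{J_1}-\eta_{J_2}|/\delta\asymp M^{k-1/2}.$$
Then choose two points of $[I]$ whose images $t_1,t_2$ under $\xi$ satisfy $c_1\le\Delta|t_1-t_2|\le1$. Let $I_1,I_2$ be the children containing these points. On $\hat I_1\cup\hat I_2$, each $F_{J_j}$ varies by $O(M^{-1/2})\,n(I,J_j)$. There are two cases.

- If $|F_{J_j}(t_1)|\le n(I,J_j)/2$ for some $j$, then $|F_{J_j}|\le\frac34n(I,J_j)$ on $\hat I_1$.
- Otherwise, consider the difference of the arguments of the terms $J_1$ and $J_2$ in (6.1). It varies by $O(M^{-1/2})$ on each $\hat I_l$, and from $t_1$ to $t_2$ it changes by $\pm\Delta|t_1-t_2|+O(M^{-1/2})$. So on one $\hat I_l$ it stays at distance at least $c_1/4$ from $2\pi\mathbb Z$. There the triangle inequality for these two terms gains a fixed fraction of the smaller one.

In both cases, for $M$ large, there are $j,l\in\{1,2\}$ and a constant $c_2\in(0,\frac12]$ such that
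$$n(I_l,J)\le\bar n-c_2\,p_{J_j}n(I,J_j).$$
The Cauchy–Schwarz inequality gives
$$n(I_l,J)^2\le(1-c_2p_{J_j})\sum_{J'}p_{J'}n(I,J')^2.$$
For the other children the same bound holds without the first factor. Since $\mu$ is a Gibbs measure, $p_{J_j}$ and $\mu_{I_l}/\mu_I$ are bounded below in terms of $M$. Summing over the children, and then over $I$ and $J$, proves the claim. ∎

Consider the entire family of matrices
$$K(z)=\big(\delta^{1/2}B_b^{z/2}e^{-i\xi_b\eta_a/\delta}B_a^{z/2}\big),\qquad K(1)=K_w.$$
Lemma 6.2 gives $\|K(z)\|\le C$ on $\operatorname{Re}z=0$. Lemma 6.4 gives $\|K(z)\|\le C\delta^{\varepsilon_3}$ on $\operatorname{Re}z=q$. By the three-lines theorem, $\|K_w\|\le C\delta^{\varepsilon_3/q}$. This completes the proof of Proposition 5.1, and hence of Theorems 1, 2, A and B. ∎
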